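\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,booktabs,microtype}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\CP}{\mathbb{CP}^{2}}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^{2}}

\title[Exotic four-manifolds of signature one]{Exotic Four-Manifolds of Signature One and Free Cyclic Actions from the Quintic del Pezzo Surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\raggedbottom

\begin{abstract}
We show that every finite cyclic group $\Z/m$ is the fundamental group of a closed minimal symplectic four-manifold with signature $1$ and Euler characteristic $11$. The previous bound was $31$. The universal cover is a minimal symplectic exotic copy of $(6m-1)\CP\#(5m-1)\CPb$; for $m=1$ this is an exotic $5\CP\#4\CPb$. The manifolds are glued from four quintic del Pezzo surfaces, a projective plane, and a product of curves along normal crossing divisors. Every larger admissible Euler characteristic also occurs. More generally, each finite cyclic group is realized at every lattice point with $\sigma\geq1$ and $\chi_h\geq\min(3\sigma,\sigma+118)$.
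\end{abstract}
\maketitle

\section{Introduction}

We study how small a symplectic four-manifold with positive signature and finite cyclic fundamental group can be. At signature one, such a manifold has Euler characteristic $3,7,11,15,\ldots$. We realize all of these values except the first two, for every finite cyclic group.

\begin{theorem}\label{thm:main}
For all integers $m\geq1$ and $\chi\geq3$, there is a closed minimal symplectic four-manifold $Z_{m,\chi}$ with
\[
\pi_1(Z_{m,\chi})\cong\Z/m,\qquad
(e,\sigma,\chi_h,c_1^2)(Z_{m,\chi})=(4\chi-1,\,1,\,\chi,\,8\chi+1).
\]
Its universal cover is minimal symplectic, carries a free symplectic action of $\Z/m$, and is homeomorphic but not diffeomorphic to
\[
(2m\chi-1)\CP\#(2m\chi-m-1)\CPb.
\]
In particular, $Z_{m,3}$ has $(e,\sigma,\chi_h,c_1^2)=(11,1,3,25)$, and its universal cover is an exotic $(6m-1)\CP\#(5m-1)\CPb$.
\end{theorem}

As usual, $\chi_h=(e+\sigma)/4$ and $c_1^2=2e+3\sigma$, and symplectic manifolds are oriented by their symplectic forms.

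Akhmedov, Park, Sakall{\i} and Yeung obtained signature one and fundamental group $\Z/m$, $m\geq2$, first with $e=43$ \cite{APSY1} and then with $e=35$ and $e=31$ \cite{APSY2}. Simply connected examples with $e=35$ appear in \cite{ASY}. All of these draw their positive signature from the Cartwright-Steger surface, and we know of no smaller earlier examples other than $\CP$. At signature zero, Baykur \cite{Bay} recently reached $e=8$, improving on \cite{BH}.

The proof of Theorem~\ref{thm:main} uses no ball quotient. The complement of the ten lines on the quintic del Pezzo surface has logarithmic Chern numbers $(\bar c_1^{\,2},\bar c_2)=(5,2)$, so it contributes $1/3$ to the signature of a manifold glued from such complements. Four copies, together with the complement of four general lines in $\CP$, give signature one.

Several of the ingredients come from earlier work. Gluing rational surfaces with triple points to obtain positive signature goes back to Mumford \cite{Mum}. Symplectic sums along intersecting surfaces are due to Symington and McDuff-Symington \cite{Sym,MS}; see also \cite{TMZ2}. We need a variant in which one cycle of corners winds twice, so we prove the gluing statement here. The way one commutation relation kills generators of a surgered product follows Akhmedov-Park \cite{AP} and Baldridge-Kirk \cite{BK}, and a vanishing boundary commutator is also the key point in \cite{Bay}.

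Torus sums extend the result to every positive signature.

\begin{theorem}\label{thm:geography}
Let $m\geq1$, $\sigma\geq1$, and $\chi\geq\min(3\sigma,\sigma+118)$ be integers. There is a closed minimal symplectic four-manifold with fundamental group $\Z/m$, signature $\sigma$, and $\chi_h=\chi$. Its universal cover is minimal symplectic and is homeomorphic but not diffeomorphic to $(2m\chi-1)\CP\#(2m\chi-m\sigma-1)\CPb$.
\end{theorem}

The first bound replaces the ray $(e,\sigma)=(35k,k)$ of \cite[Corollary~1.2]{APSY2} by $(11k,k)$. The second covers all points of positive signature with $c_1^2\leq9\chi_h-118$. If the Bogomolov-Miyaoka-Yau inequality $c_1^2\leq9\chi_h$ holds for these symplectic manifolds, as conjectured, it is optimal up to the additive constant. For other constructions on or near this line, see \cite{Sti,RU,FHP,BSS}. At signature one, we do not decide whether $e=7$ occurs, or whether $e=3$ occurs other than for $\CP$.

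Section~\ref{sec:gluing} sets up the gluing. Sections~\ref{sec:rational} and~\ref{sec:product} describe the blocks, and Section~\ref{sec:group} computes the fundamental group. Theorem~\ref{thm:main} is proved in Section~\ref{sec:covers}, and Theorem~\ref{thm:geography} in Section~\ref{sec:larger}.

Throughout, $\Sigma_g$ is the closed oriented surface of genus $g$, $\nu T$ is an open tubular neighborhood of $T$, and $[x,y]=xyx^{-1}y^{-1}$. Angles take values in $\R/\Z$, and paths are composed from left to right.

\section{Gluing along normal crossing divisors}
\label{sec:gluing}

A \emph{block} is a smooth projective surface $X$ with a simple normal crossing divisor $\Delta$ such that $K_X+\Delta$ is ample. Choose a K\"ahler form in the class $K_X+\Delta$. By the regularization theorem of \cite{TMZ}, it can be deformed through cohomologous symplectic forms to a form $\omega$ with the following normal form. Each component $L$ of $\Delta$ has a disk bundle neighborhood on which
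\begin{equation}\label{eq:collar}
\omega=\beta+d(\rho\alpha).
\end{equation}
Here $\beta$ is pulled back from an area form on $L$, $\rho=\pi|z|^2$ on the fibers, and $\alpha$ is a connection form of period one. Near a double point there are polar coordinates with
\[
\omega=d\rho_1\wedge d\theta_1+d\rho_2\wedge d\theta_2 .
\]
In these coordinates the component $\{\rho_1=0\}$ has $\rho=\rho_1$, $\alpha=d\theta_1$, and projection $(\rho_2,\theta_2)$, and symmetrically for the other component.

Cut $X$ open along $\Delta$, by treating each $\rho\geq0$ as a collar coordinate. The result is a compact symplectic manifold with corners whose interior is $X\setminus\Delta$. Each double point becomes a torus, which we call a \emph{corner}. Each component $L$ becomes a \emph{wall}, also denoted $L$. It is a circle bundle whose base is $L$ with every double point replaced by a boundary circle, and its fiber is the meridian of $L$. The \emph{area} of the wall is $\int_L\beta$. Its \emph{degree} is $L^2$, which is the Euler number relative to the coordinates at the corners.

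\begin{lemma}\label{lem:map}
Let $L,L'$ be walls with diffeomorphic bases and equal areas. Match their corners by a bijection, and assign an integer $s$ to each matched pair so that
\begin{equation}\label{eq:degree}
\deg L+\deg L'+\sum s=0.
\end{equation}
Then there is a fiber-reversing bundle map $L\to L'$ covering an area-preserving diffeomorphism and given near each matched pair by
\begin{equation}\label{eq:map}
\rho_2'=\rho_2,\qquad\theta_2'=\theta_2,\qquad\theta_1'=-\theta_1-s\theta_2,
\end{equation}
where $L=\{\rho_1=0\}$ and $L'=\{\rho_1'=0\}$.
\end{lemma}

\begin{proof}
Moser's theorem gives the map of bases. A fiber-reversing lift is a section of the tensor product of the two circle bundles. Near the boundary, \eqref{eq:map} prescribes the section $\theta_1+\theta_1'=-s\theta_2$. It extends exactly when its total winding number $-\sum s$ equals $\deg L+\deg L'$.
\end{proof}

For $s=1$, condition \eqref{eq:degree} is the triple point formula of semistable degenerations \cite{Fri}. Let $\mu,\mu'$ be the fibers of $L,L'$, and let $\xi,\xi'$ be the fibers of the other walls at a matched pair of corners. By \eqref{eq:map}, in the first homology of the corner torus,
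\begin{equation}\label{eq:fibers}
\mu'=-\mu,\qquad \xi'=\xi-s\mu.
\end{equation}

We glue in two stages. Suppose that a first-stage gluing matches two corners with $s=0$, and that the other walls at these corners are not glued in the first stage. By \eqref{eq:map}, those two walls and their collars \eqref{eq:collar} fit together smoothly. We call this a \emph{seam}, and regard walls joined by seams as a single wall; areas and degrees add. In the second stage, Lemma~\ref{lem:map} is applied to the remaining walls.

Once every wall is glued, the corners not lying in seams fall into \emph{cycles}. We write a cycle as a cyclic sequence of corners $(L_1,L_1')(L_2,L_2')\cdots$, where the gluing of the wall containing $L_i'$ to the wall containing $L_{i+1}$ matches the $i$th corner with the next one. These gluings are the \emph{sides} of the cycle. A \emph{square} has four corners and $s=0$ on every side. A \emph{triangle} has three corners, and a \emph{hexagon} has six, with $s=1$ on every side.

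\begin{proposition}\label{prop:gluing}
Glue a finite set of blocks so that every cycle is a square, a triangle, or a hexagon. Assume that all walls have planar bases with nonempty boundary, except for one glued pair, one member of which is the wall of a block $(\Sigma_2\times\Sigma_g,\Sigma_2\times\{\mathrm{pt}\})$. The result is a closed oriented four-manifold $M$ with $e(M)=\sum e(X\setminus\Delta)$, in which the cycles give disjoint tori with trivial normal bundles. There is a closed two-form $\omega_0$ on $M$ with the following properties.
\begin{enumerate}
\item It restricts to zero on these tori and is symplectic away from the tori of the hexagons. Near the torus of a hexagon it is $dP_1\wedge d\theta_1+dP_2\wedge d\theta_2$ on $T^2\times D^2$, where $P_1+iP_2=z^2$.
\item It agrees with the forms on the blocks outside thin collars, and $\int_M\omega_0^2$ is within $1/2$ of $\sum(K_X+\Delta)^2$.
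\item On the complement of the tori, the canonical class of $\omega_0$ equals $[\omega_0]$ in real cohomology.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $0<\delta\ll\varepsilon$, with $\varepsilon$ small, and delete the region $\{\rho_1,\rho_2<\varepsilon\}$ at each corner in a cycle. For each glued pair of walls, join the collars to form a neck, with coordinate $r=\rho$ on one side and $r=-\rho'$ on the other. On the two sides the form is $\beta+d(r\alpha_\pm)$, where $\alpha_\pm$ are connections on the same bundle. Put $\gamma=\alpha_+-\alpha_-$. Choose a smooth nondecreasing function $h$ with $h(r)=\max(r,0)$ for $|r|\geq\delta$ and $h(r)-h(-r)=r$. On the neck, set
\[
\omega_0=\beta+d\bigl(r\alpha_-+h(r)\gamma\bigr).
\]
Its square is $2(\beta+r\,d\alpha_-+h\,d\gamma)\wedge dr\wedge\alpha_-$, which is positive for small $\delta$. Near a corner we have $\gamma=-s\,d\theta_2$, and
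\begin{equation}\label{eq:moment}
\omega_0=dr\wedge d\theta_1+d\bigl(\rho_2+s(r-h(r))\bigr)\wedge d\theta_2 .
\end{equation}
In particular, the first stage does not alter the form near a seam. The modifications therefore do not interfere with one another.

By \eqref{eq:fibers}, one step around a cycle replaces the basis $(\xi,\mu)$ by $(-\mu,\xi-s\mu)$. This transformation has order four for $s=0$ and order three for $s=1$. Thus the angle coordinates close up around each cycle. The neighborhood of the deleted region is $T^2\times\text{annulus}$, with $\omega_0=dP_1\wedge d\theta_1+dP_2\wedge d\theta_2$ for a moment map $P$.

View $\xi,\mu$ as linear functions on the target of $P$. Away from the necks, $P$ maps each quadrant $\{\rho_1,\rho_2\geq0\}$ linearly to the cone where its two fibers are nonnegative. For a square, these cones are the four quadrants of the plane. For a triangle they are
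\[
\{\xi\geq0,\ \mu\geq0\},\qquad\{\mu\leq0,\ \xi\geq\mu\},\qquad\{\mu\geq\xi,\ \xi\leq0\},
\]
which also tile the plane. In the necks, \eqref{eq:moment} rounds the bends of this piecewise linear map. In both cases $P$ embeds a collar of the boundary as the outer collar of a disk $B\subset\R^2$, and we fill in $T^2\times B$ with its standard form. The annulus of a hexagon is the double cover of that of a triangle, and we fill it with the double cover of $T^2\times B$ branched along $T^2\times\{0\}$.

This proves (1). Topologically, we have restored the deleted regions and identified the corners of each cycle. The Euler characteristic is additive because walls and corners have Euler characteristic zero. The total volume changes by $O(\delta)$, which proves (2).

For (3), choose on each block a unitary connection on the line bundle $K_X+\Delta$ with Chern form $\omega$. Over $X\setminus\Delta$ this is the canonical bundle. Its local frames along $\Delta$, namely $z_1^{-1}dz_1\wedge dz_2$ and $(z_1z_2)^{-1}dz_1\wedge dz_2$, are invariant under the local circle actions. Normalize local connection forms so that their differential is $\omega$. Stokes' theorem gives the following property:
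\begin{quote}
$(*)$ On an orbit of one of the local circle actions, the integral of the connection form in the invariant framing equals the value of the moment map.
\end{quote}
Treat the necks in the order in which they were formed. Extend the connection from one side across the neck, with Chern form $\omega_0$. Property $(*)$ persists, since moving an orbit changes both quantities by the area swept out. By \eqref{eq:moment}, the moment maps of the two sides match with no additive constant. On the far side, the extended connection therefore differs from the given one by a closed one-form whose periods vanish on the fiber and on all corner tori.

For a planar base these circles generate the first homology of the wall. The difference is then exact, and the connections can be patched without changing the Chern form. For the exceptional pair, we first cancel the remaining periods by adding a closed one-form pulled back from $\Sigma_2$ to the connection on $\Sigma_2\times\Sigma_g$. We obtain a connection on the canonical bundle with Chern form $\omega_0$ outside neighborhoods of the tori.
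\end{proof}

\section{The rational blocks}
\label{sec:rational}

The quintic del Pezzo surface $S$ is $\CP$ blown up at four general points. It contains ten lines, each of square $-1$, whose intersection graph is the Petersen graph. Their sum $\Delta$ lies in $|-2K_S|$. Thus $(S,\Delta)$ is a block with
\begin{equation}\label{eq:dp}
(K_S+\Delta)^2=5,\qquad e(S\setminus\Delta)=7-(20-15)=2.
\end{equation}
The plane with four general lines $\ell,\ell_0,\ell_1,\ell_2$ is a block with
\begin{equation}\label{eq:plane}
(K+\Delta)^2=1,\qquad e(\CP\setminus\Delta)=1.
\end{equation}
The group $\pi_1(\CP\setminus\Delta)\cong\Z^3$ is abelian, and the four meridians sum to zero in it. In both blocks, each wall has area one and its base is a pair of pants.

We use the plane, one \emph{central} copy of $S$, and three \emph{outer} copies. Indices of $E$ and $\ell$ are read modulo three, and those of all other lines modulo six. Label the lines of the central copy $D,E_0,E_1,E_2,z_0,\ldots,z_5$ so that its corners are
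\[
(D,E_i),\qquad(E_k,z_k),\qquad(z_k,z_{k+1}).
\]
The outer copies are indexed by the ordered pairs
\begin{equation}\label{eq:pairs}
(j,k)=(0,1),\ (4,2),\ (3,5).
\end{equation}
We write $j'=k$ and $k'=j$ for such a pair. The copy $(j,k)$ contains two pentagons of lines, namely $u_i,p_i,x_i,y_i,q_i$ in this cyclic order for $i=j,k$. Its other five corners, the \emph{spokes}, are
\[
(u_j,u_k),\quad(p_j,y_k),\quad(x_j,p_k),\quad(y_j,q_k),\quad(q_j,x_k).
\]
Both labelings are standard descriptions of the Petersen graph.

The first-stage gluings are
\begin{equation}\label{eq:first}
E_i\sim\ell_i,\qquad z_k\sim u_k,\qquad q_k\sim p_{k+1}.
\end{equation}
The gluing $E_i\sim\ell_i$ matches $(E_i,D)$ with $(\ell_i,\ell)$ in a seam. The three seams join $D$ and $\ell$ into a wall $C$ with closed base of genus two, area two, and degree zero. The gluing $q_k\sim p_{k+1}$ matches the spoke at $q_k$ with the spoke at $p_{k+1}$ in a seam. This produces the walls
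\begin{equation}\label{eq:F}
\begin{aligned}
F_0&=x_1\cup x_0,& F_1&=y_0\cup x_4,& F_2&=y_4\cup y_5,\\
F_3&=x_5\cup y_2,& F_4&=x_2\cup x_3,& F_5&=y_3\cup y_1.
\end{aligned}
\end{equation}
Each has a four-holed sphere as base, area two, and degree $-2$. In the second stage we glue
\begin{equation}\label{eq:second}
F_k\sim F_{k+3}.
\end{equation}
The wall $C$ will be glued in the next section.

The seams use $18$ of the $66$ corners. Each of the other $48$ occurs exactly once in the following table, which specifies all remaining matchings and integers $s$.

\medskip
\begin{center}
\begin{tabular}{@{}llc@{}}
\toprule
Cycle & Corners & $s$\\
\midrule
$Q_{jk}$, for $(j,k)$ in \eqref{eq:pairs} & $(E_j,z_j)(u_j,u_k)(z_k,E_k)(\ell_k,\ell_j)$ & $0$\\
$R_k$, for $k\in\Z/6$ & $(z_k,z_{k+1})(u_{k+1},p_{k+1})(q_k,u_k)$ & $1$\\
$A_1$ & $(y_0,q_0)(p_1,x_1)(y_2,x_2)$ & $1$\\
$A_2$ & $(y_1,q_1)(p_2,x_2)(x_4,y_4)$ & $1$\\
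$A_3$ & $(y_4,q_4)(p_5,x_5)(x_1,y_1)$ & $1$\\
$A_4$ & $(x_0,y_0)(x_3,y_3)(y_5,x_5)$ & $1$\\
$H$ & $(y_2,q_2)(p_3,x_3)(x_4,p_4)(q_3,y_3)(y_5,q_5)(p_0,x_0)$ & $1$\\
\bottomrule
\end{tabular}
\end{center}
\medskip

By \eqref{eq:F}, every side in the table is one of the gluings \eqref{eq:first} or \eqref{eq:second}. Condition \eqref{eq:degree} holds in each case. For $E_i\sim\ell_i$, the degrees are $-1,1$ and the values of $s$ are $0,0,0$. For $z_k\sim u_k$ and $q_k\sim p_{k+1}$, the degrees are $-1,-1$ and the values are $1,1,0$. For $F_k\sim F_{k+3}$, the degrees are $-2,-2$ and the values are $1,1,1,1$.

Let $Y$ be the resulting manifold, with boundary $C$. Let $T\subset Y$ be the torus of the single hexagon $H$.

\section{The product block}
\label{sec:product}

Fix $m\geq1$ and put $g=\chi-2\geq1$. The last block is $(\Sigma_2\times\Sigma_g,\Sigma_2\times\{\mathrm{pt}\})$, with a product form. It has
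\begin{equation}\label{eq:product}
(K+\Delta)^2=8g-4,\qquad e(X\setminus\Delta)=4g-2,
\end{equation}
and its wall has area two and degree zero. Cut open, it is $\Sigma_2\times V$, where $V$ has genus $g$ and one boundary circle.

Write $\Sigma_2=U_1\cup U_2$ as a union of one-holed tori, and take a base point in $\partial U_1\times\partial V$. Let $a_i,b_i$ be standard generators of $\pi_1(U_i)$, and let $c_j,d_j$, $1\leq j\leq g$, be standard generators of $\pi_1(V)$. For each such pair $x,y$, the Dehn twists about curves parallel to $x$ and $y$, with suitable signs, act by $y\mapsto yx$ and by $x\mapsto xy$, respectively, and fix the other generators.

Using primes for disjoint parallel curves, perform Luttinger surgeries \cite{ADK} on the following tori and curves:
\[
(a_1'\times c_1',\,a_1'),\quad(b_1'\times c_1'',\,b_1'),\quad
(a_2'\times c_j',\,c_j'),\quad(a_2''\times d_j',\,d_j')\qquad(1\leq j\leq g).
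\]
The coefficient is $\pm1/m$ on $a_2'\times c_1'$ and $\pm1$ on the other tori. For $g=1$ these are, up to signs, the surgeries of \cite[Section~9]{AP}. Call the result $N$.

A Luttinger surgery on a product torus along its fiber circle changes the monodromy of a surface bundle by a power of the Dehn twist about that circle. Hence $U_1\times V$ becomes a $U_1$-bundle over $V$ whose monodromy is trivial along every generator except $d_1$. Likewise, $U_2\times V$ becomes a $V$-bundle over $U_2$ with trivial monodromy along $a_2$. The two bundles meet in the product $\partial U_1\times V$. Choose the signs and the order of the parallel curves so that the monodromy relations are
\begin{equation}\label{eq:relations}
\begin{aligned}
d_1b_1d_1^{-1}&=b_1a_1,& d_1a_1d_1^{-1}&=a_1b_1a_1,\\
b_2c_jb_2^{-1}&=c_jd_j,& b_2d_jb_2^{-1}&=d_j(c_jd_j)^{m_j},
\end{aligned}
\end{equation}
where $m_1=m$ and $m_j=1$ for $j>1$. By van Kampen's theorem, $\pi_1(N)$ is generated by the $a_i,b_i,c_j,d_j$. Its defining relations are \eqref{eq:relations}, the relation of $\pi_1(\Sigma_2)$, and the commutation relations given by the trivial monodromies. The latter include $[b_1,c_1]=1$.

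\begin{lemma}\label{lem:product}
The following hold in any homomorphic image of $\pi_1(N)$.
\begin{enumerate}
\item If $[b_1,b_2]=1$, then $a_1=b_1=1$.
\item If $b_2=1$, then the fiber of the wall $\partial N$ is trivial.
\end{enumerate}
The quotient of $\pi_1(N)$ by the normal closure of $\pi_1(\partial N)$ is $\Z/m$.
\end{lemma}

\begin{proof}
If $b_1$ commutes with $b_2$, then it commutes with $d_1=c_1^{-1}b_2c_1b_2^{-1}$. The first line of \eqref{eq:relations} gives $a_1=1$ and then $b_1=1$. If $b_2=1$, the second line gives $d_j=1$ and $c_j^{m_j}=1$, so the fiber $\prod_j[c_j,d_j]$ is trivial. Killing all the $a_i,b_i$ therefore leaves $\langle c_1\mid c_1^m\rangle$.
\end{proof}

We now glue $\partial N$ to $C$. A regular neighborhood of $b_1\vee b_2$ in $\Sigma_2$ is a pair of pants, and so is its complement. Choose the map of bases to carry this neighborhood to the base of $\ell$, up to isotopy, with $b_1$ parallel to the seam at $\ell_0$ and $b_2$ parallel to the seam at $\ell_2$.

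Let $\mu,\mu_i$ be the meridians of $\ell,\ell_i$. In the abelian group $\pi_1(\CP\setminus\Delta)$, the loops $b_1,b_2$ equal $\pm\mu_0,\pm\mu_2$ modulo $\mu$. Rotating the fibers by a map $\Sigma_2\to S^1$ changes the two multiples of $\mu$ independently. We choose the gluing so that
\begin{equation}\label{eq:lifts}
b_1=\pm\mu_0,\qquad b_2=\pm(\mu_2+\mu)=\mp(\mu_0+\mu_1).
\end{equation}
Define
\[
Z=Z_{m,\chi}=Y\cup_C N.
\]
Thus $Z$ is obtained from a manifold $M$ as in Proposition~\ref{prop:gluing} by Luttinger surgeries away from the collars.

\section{The fundamental group}
\label{sec:group}

\begin{proposition}\label{prop:group}
We have $\pi_1(Z\setminus\nu T)\cong\Z/m$, and $\pi_1(\partial\nu T)$ maps trivially to this group. Consequently $\pi_1(Z)\cong\Z/m$.
\end{proposition}

Write $G=\pi_1(Z\setminus\nu T)$. We first kill the groups of the five rational blocks, and then the loops that pass from one block to another.

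\begin{lemma}\label{lem:meridians}
For each rational block, the map $\pi_1(X\setminus\Delta)\to G$ is trivial.
\end{lemma}

\begin{proof}
Since $X$ is simply connected, $\pi_1(X\setminus\Delta)$ is normally generated by meridians. Call a line \emph{dead} if its meridian is trivial in $G$. This does not depend on base paths, and it passes across gluings and seams. We use three further rules.
\begin{itemize}
\item[(a)] Opposite sides of a square have the same fiber up to sign.
\item[(b)] In a triangle, the difference of the two fibers at a corner is, up to sign, the fiber of the opposite side.
\item[(c)] In the fundamental group of the wall of a line of square $-1$, the fiber is a product of meridians of the three lines that meet it, one from each corner.
\end{itemize}
Rules (a) and (b) are \eqref{eq:fibers}. Rule (c) is the boundary relation in a circle bundle of degree $-1$ over a pair of pants.

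The loops $b_1,b_2$ lie in the plane block, so they commute in $G$. Lemma~\ref{lem:product} gives
\begin{equation}\label{eq:a1}
a_1=b_1=1,
\end{equation}
and by \eqref{eq:lifts} the lines $\ell_0$ and $E_0$ are dead. Rule (a) for $Q_{01}$ and $Q_{35}$ kills $z_1$ and $z_5$. The lines meeting $z_0$ are $E_0,z_1,z_5$, so (c) kills $z_0$. Rule (a) for $Q_{01}$ now kills $E_1$ and $\ell_1$.

By \eqref{eq:lifts}, $b_2=1$. Lemma~\ref{lem:product} then kills $\ell$ and $D$. The four meridians in the plane sum to zero, so $\ell_2$ and $E_2$ are dead as well. Rule (a) kills every $z_k$ and $u_k$, and rule (b) for the triangles $R_k$ kills every $p_k$ and $q_k$.

The line $x_k$ meets $y_k$, $p_k$, and one of $p_{k'},q_{k'}$. By (c), the two fibers at the corner $(x_k,y_k)$ have the same image in $G$. All three corners of $A_4$ are of this kind, so (b) kills its three sides. These are the three gluings \eqref{eq:second}. Hence every $x_k$ and $y_k$ is dead.
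\end{proof}

\begin{proof}[Proof of Proposition~{\rm\ref{prop:group}}]
By Lemma~\ref{lem:meridians}, two paths with the same endpoints in one rational block are homotopic in $Z\setminus\nu T$. We may therefore treat each of these blocks as a point, and record a path by the walls it crosses.

Let $e_i$ be the path from the central block to the plane through $E_i$. Let $g_k$ be the path from the central block to an outer block through $z_k$. A small loop around the torus of any cycle other than $H$ bounds a disk. The triangle $R_k$ thus shows that the crossing from $q_k$ to $p_{k+1}$ is
\begin{equation}\label{eq:crossing}
g_k^{-1}g_{k+1}.
\end{equation}
The squares show that the loops $h_k=g_kg_{k'}^{-1}$ satisfy $h_k=e_ke_{k'}^{-1}$, with the indices of $e$ read modulo three.

In the base of $C$, the curve $a_1$ can be made disjoint from the seam at $\ell_2$, and it crosses the seam at $\ell_0$ once. It is therefore freely homotopic to $(e_0e_1^{-1})^{\pm1}$, and \eqref{eq:a1} gives $e_0=e_1$. With $\lambda=e_2e_0^{-1}$, we obtain
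\begin{equation}\label{eq:h}
h_0=h_1=1,\qquad h_2=h_5=\lambda,\qquad h_3=h_4=\lambda^{-1}.
\end{equation}

We approach the first line of $F_k$ in \eqref{eq:F} along $g_k$, and the second along $g_{k+1}$. By \eqref{eq:crossing}, these approaches agree across the seam. Let $t_k$ be the loop that approaches $F_k$, crosses to $F_{k+3}$, and returns along the approach to that wall. The walls are connected, so $t_k$ does not depend on the crossing point. Also $t_{k+3}=t_k^{-1}$. The image of $\pi_1(Y\setminus\nu T)$ in $G$ is generated by $\lambda,t_0,t_1,t_2$.

Both $x_k$ and $y_k$ are approached along $g_{k'}$. In the word of a cycle, the corner $(x_k,y_k)$ therefore contributes $1$, while the two corners $(y_k,q_k)(p_{k+1},x_{k+1})$ contribute
\[
g_{k'}\,(g_k^{-1}g_{k+1})\,g_{(k+1)'}^{-1}=h_k^{-1}h_{k+1}.
\]
By \eqref{eq:h}, this is $1,\lambda,\lambda^2$ for $k=0,1,4$, respectively. Reading the walls from \eqref{eq:F}, we find that $A_1,A_2,A_3,A_4$ give
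\[
t_0t_4=1,\qquad\lambda t_4t_2=1,\qquad\lambda^2t_3t_5=1,\qquad t_1t_5t_3=1.
\]
The first relation says $t_1=t_0$, and then the fourth says $t_2=1$. The second and third become $t_0=\lambda$ and $t_0=\lambda^2$. Hence $\lambda=t_0=t_1=t_2=1$.

Thus $\pi_1(Y\setminus\nu T)$ maps trivially to $G$, and in particular so does $\pi_1(\partial\nu T)$. By van Kampen's theorem, $G$ is the quotient of $\pi_1(N)$ by the normal closure of $\pi_1(\partial N)$. This is $\Z/m$ by Lemma~\ref{lem:product}.
\end{proof}

\section{The symplectic form and the universal covers}
\label{sec:covers}

A Luttinger surgery reglues a neighborhood of a Lagrangian torus by a symplectomorphism of its collar. The form of Proposition~\ref{prop:gluing} therefore induces a closed form on $Z$ with the same volume, again denoted $\omega_0$. It is symplectic away from $T$. We remove the degeneracy along $T$ by a variant of Gompf's perturbation \cite[Lemma~1.6]{Gompf}.

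\begin{lemma}\label{lem:form}
There is a continuous family of symplectic forms $\omega_t$ on $Z$, for small $t>0$, which converges to $\omega_0$ and makes $T$ symplectic.
\end{lemma}

\begin{proof}
The meridian of $T$ is nullhomotopic in $Z\setminus\nu T$, so some closed surface has intersection number one with $T$. Hence there is a closed two-form $\eta$ with $\int_T\eta=1$. After adding an exact form, we may assume that $\eta=d\theta_1\wedge d\theta_2$ on the neighborhood $T^2\times D^2$ of Proposition~\ref{prop:gluing}(1).

Let $\tau$ be pulled back from a compactly supported two-form on $D^2$, chosen so that $\eta\wedge\tau$ is nonnegative everywhere and positive along $T$. Put $\omega_t=\omega_0+t(\eta+\tau)$. On $T^2\times D^2$ we have $\omega_0\wedge\eta=\omega_0\wedge\tau=0$, and so
\[
\omega_t^2=\omega_0^2+2t^2\,\eta\wedge\tau>0.
\]
On the compact remainder of $Z$, the form $\omega_0$ is nondegenerate, and hence so is $\omega_t$ for small $t$.
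\end{proof}

Let $K$ be the canonical class of these forms. Let $T_1,T_2,\ldots$ be the tori of the cycles together with the cores of the Luttinger surgeries. They are disjoint, have square zero, and have zero $\omega_0$-area. By Proposition~\ref{prop:gluing}(3), the class $K-[\omega_0]$ vanishes outside their neighborhoods. Thus
\begin{equation}\label{eq:K}
K=[\omega_0]+\sum_i r_i\,\mathrm{PD}[T_i],\qquad r_i\in\R.
\end{equation}
It follows that $K^2=[\omega_0]^2$. Since $K^2$ is an integer, Proposition~\ref{prop:gluing} and equations \eqref{eq:dp}, \eqref{eq:plane}, \eqref{eq:product} give
\begin{equation}\label{eq:numbers}
\begin{aligned}
c_1^2(Z)&=4\cdot5+1+(8g-4)=8\chi+1,\\
e(Z)&=4\cdot2+1+(4g-2)=4\chi-1.
\end{aligned}
\end{equation}
Therefore $\sigma(Z)=1$ and $b_2^+(Z)=2\chi-1>1$.

\begin{lemma}\label{lem:minimal}
No finite cover of $Z$, including $Z$ itself, contains a smoothly embedded sphere of square $-1$.
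\end{lemma}

\begin{proof}
A finite cover has $b_2^+>1$. The forms $\omega_t$ and equation \eqref{eq:K} pull back to it, and the preimage of each $T_i$ is a union of tori of square zero. We keep the same notation on the cover. By Taubes \cite{T1,T2}, $K$ is a Seiberg--Witten basic class, and every basic class $\kappa$ satisfies $\kappa\cdot[\omega_t]\leq K\cdot[\omega_t]$.

Suppose that $E$ is the class of an embedded sphere of square $-1$. Then $K\cdot E$ is odd, and we orient the sphere so that $K\cdot E=-k<0$. Reflection in $E$ is induced by a diffeomorphism, so $K-2kE$ is also basic. Hence $[\omega_t]\cdot E\geq0$ for all small $t$, and so $[\omega_0]\cdot E\geq0$.

By the adjunction inequality \cite{KM}, basic classes vanish on embedded tori of square zero. Applying this to $K$ and $K-2kE$ gives $E\cdot[T_i]=0$. Now \eqref{eq:K} yields $K\cdot E=[\omega_0]\cdot E\geq0$, a contradiction.
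\end{proof}

The last step is the argument of \cite[Section~5]{APSY2}.

\begin{lemma}\label{lem:exotic}
Let $W$ be a closed symplectic four-manifold with fundamental group $\Z/m$, odd intersection form, and $\chi_h(W)=\chi>\sigma(W)=\sigma\geq1$. Its universal cover $\widetilde W$ is homeomorphic but not diffeomorphic to $(2m\chi-1)\CP\#(2m\chi-m\sigma-1)\CPb$.
\end{lemma}

\begin{proof}
Since $H_2(\Z/m;\Z)=0$, Hopf's theorem shows that $H_2(\widetilde W;\Z)\to H_2(W;\Z)$ is onto. The class $w_2(\widetilde W)$ is nonzero on a preimage of a class of odd square, so $\widetilde W$ has odd intersection form. Its Euler characteristic and signature are $m$ times those of $W$. The form is therefore indefinite with the stated Betti numbers, and Freedman's theorem \cite{F} gives the homeomorphism. The manifold $\widetilde W$ has a nonzero Seiberg--Witten invariant \cite{T1}. The connected sum has none, because it contains at least two copies of $\CP$.
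\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{thm:main}}]
Proposition~\ref{prop:group} gives the fundamental group, Lemma~\ref{lem:form} the symplectic form, and \eqref{eq:numbers} the characteristic numbers. Both $Z$ and its universal cover are minimal by Lemma~\ref{lem:minimal}. A unimodular form of signature one is odd, so Lemma~\ref{lem:exotic} applies. The deck transformations give the free symplectic action.
\end{proof}

\section{Larger signature}
\label{sec:larger}

\begin{lemma}\label{lem:sum}
Let $W$ be a closed simply connected minimal symplectic four-manifold with $b_2^+>1$ that contains a symplectic torus of square zero. Let $W'$ be the symplectic sum of $W$ and $Z_{m,\chi}$ along this torus and $T$. Then $W'$ has fundamental group $\Z/m$ and odd intersection form, and it contains a symplectic torus of square zero. Both $W'$ and its universal cover are minimal. The invariants $\chi_h$ and $\sigma$ add.
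\end{lemma}

\begin{proof}
The group of the torus complement in $W$ is normally generated by the meridian. Proposition~\ref{prop:group} shows that it maps trivially to $\pi_1(W')$ and that $\pi_1(W')\cong\Z/m$. The universal cover is then the sum of the universal cover of $Z_{m,\chi}$ with $m$ copies of $W$.

Usher's theorem \cite{U} says that a symplectic sum along surfaces of positive genus is minimal if neither surface complement contains an exceptional sphere and neither summand is an $S^2$-bundle. It gives both minimality statements.

The class $[T]$ has a dual, so $[T]^\perp/[T]$ is unimodular modulo torsion and has signature one. It is thus odd, and $Z_{m,\chi}\setminus\nu T$ contains a surface of odd square. Finally, a parallel copy of $T$ survives in $W'$, and $e$ and $\sigma$ add under torus sums.
\end{proof}

For the second bound in Theorem~\ref{thm:geography}, let $X$ be the Cartwright-Steger surface. It is a ball quotient with $(e,c_1^2)=(3,9)$. Put $\zeta=e^{2\pi i/3}$. We use the following facts from \cite[Main Theorem]{CKY}. The Albanese fibration $f:X\to\mathbb C/\Z[\zeta]$ has reduced fibers, and its general fiber has genus $19$. For a suitable origin, there is an automorphism $\varphi$ of order three with $f\circ\varphi=\zeta f$ that has exactly three fixed points in $f^{-1}(0)$, all of type $\frac13(1,1)$.

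\begin{lemma}\label{lem:cs}
For each nonzero $w\in\Z[\zeta]$, there is a smooth projective surface $Y_w$ with
\[
\chi_h(Y_w)=|w|^2+1,\qquad\sigma(Y_w)=|w|^2-11,
\]
and a fibration over $\mathbb{CP}^1$ with general fiber $F$ of genus $19$. The complement of a general fiber contains no exceptional sphere, and its fundamental group is normally generated by the image of $\pi_1(F)$.
\end{lemma}

\begin{proof}
Put $n=|w|^2$ and
\[
X_w=\{(x,p)\in X\times\mathbb C/\Z[\zeta]:f(x)=(1-\zeta)wp\}.
\]
This is a connected unramified cover of $X$ of degree $3n$. The automorphism $(x,p)\mapsto(\varphi(x),\zeta p)$ has nine fixed points. All lie over $f^{-1}(0)$, so all have type $\frac13(1,1)$. Blow them up, with total exceptional divisor $E$, and let $Y_w$ be the smooth quotient. Its canonical class pulls back to $K_{X_w}-E$. Hence $c_1^2(Y_w)=9n-3$ and $e(Y_w)=3n+15$, which gives the stated invariants.

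The coordinate $p$ induces the fibration. Its fibers are reduced except over the three fixed values of $p$. There the exceptional curves, which have square $-3$, have multiplicity equal to the order of vanishing of $f$ at the fixed point. This order is prime to three by equivariance, and the other components have multiplicity three.

Delete a general fiber. Modulo the image of $\pi_1(F)$, the fundamental group is generated by loops around the singular values. A component of multiplicity $k$ kills the $k$th power of its loop. In each fiber the multiplicities are coprime, so the quotient is trivial.

Since $p_g(Y_w)>0$, the class of an exceptional sphere is represented by the total transform of a holomorphic $(-1)$-curve \cite{FM}. If the sphere misses $F$, some fiber therefore contains a $(-1)$-curve. Let $\Gamma\subset X_w$ be the corresponding invariant curve, with multiplicities $k_i$ at the nine fixed points. Then
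\[
\Gamma^2=\sum k_i^2-3,\qquad K_{X_w}\cdot\Gamma=\sum k_i-3.
\]
As $\Gamma$ lies in fibers, $\Gamma^2\leq0$. Hence $K_{X_w}\cdot\Gamma\leq0$, contrary to the ampleness of $K_{X_w}$.
\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{thm:geography}}]
The case $\sigma=1$ is Theorem~\ref{thm:main}. Suppose next that $\sigma\geq2$ and $\chi\geq3\sigma$. Use Lemma~\ref{lem:sum} to sum $\sigma-1$ copies of $Z_{1,3}$, and then to sum the result with $Z_{m,\chi-3\sigma+3}$. This gives the required invariants, fundamental group, and minimality. Lemma~\ref{lem:exotic} identifies the universal cover.

Now suppose that $\chi\geq\sigma+118$. In an elliptic $K3$ surface, resolve the union of a section and $19$ fibers, and blow up $36$ points of the resulting surface. We obtain $B=K3\#36\CPb$ with a symplectic surface of genus $19$ and square zero. Each exceptional class meets this surface once, so its complement is simply connected and contains no exceptional sphere. The complement also contains a homologically essential Lagrangian torus, namely a rim torus of the fiber sum decomposition of $K3$. A small perturbation makes this torus symplectic \cite[Lemma~1.6]{Gompf}.

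For nonzero $w,w'\in\Z[\zeta]$, form the fiber sum of $Y_w$ and $Y_{w'}$, and sum it with $B$ along a further fiber. By Lemma~\ref{lem:cs} and Usher's theorem, the result $W$ is simply connected and minimal. It contains the torus from $B$. With $n=|w|^2+|w'|^2$, we have
\[
\chi_h(W)=(n+2)+2+2\cdot18=n+40,\qquad\sigma(W)=(n-22)-52=n-74.
\]

Every positive integer $n$ that is not a power of three arises in this way. Indeed, by Liouville's classical formula, the number of pairs $(w,w')\in\Z[\zeta]^2$ with $|w|^2+|w'|^2=n$ is $12\sum d$, where $d$ runs over the divisors of $n$ prime to three. The number of pairs with a zero entry is $12\sum\left(\frac d3\right)$, which is smaller unless $d=1$ is the only such divisor.

If $\sigma+73$ is not a power of three, take $n=\sigma+73$ and sum $W$ with $Z_{m,\chi-\sigma-113}$. Otherwise take $n=\sigma+72$, and sum $W$ first with $Z_{1,3}$ and then with $Z_{m,\chi-\sigma-115}$. In both cases the second index is at least three, and the result has signature $\sigma$ and $\chi_h=\chi$. Lemmas~\ref{lem:sum} and~\ref{lem:exotic} complete the proof.
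\end{proof}

\end{document}
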